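# The linear Landau equation for a fully interacting gas in the weak-coupling limit with vanishing noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional classical gas at equilibrium in the weak-coupling scaling. All particles interact, and each is subject to a Langevin noise that may vanish on the kinetic time scale. We prove that, on every bounded kinetic time interval, the path of a tagged particle converges to the diffusion of the linear Landau equation. No hierarchy is truncated, and the limiting collision operator comes entirely from the pair forces.

## 1. The problem and the result

Let $\Phi\ge0$ be smooth, radial and supported in the unit ball of $\mathbb R^3$, and let $F=-\nabla\Phi$. On the torus $(\mathbb R/\lambda^{-2}\mathbb Z)^3$ consider particles $z_i=(x_i,v_i)$, $0\le i\le n$, with
$$
dx_i=v_i\,dt,\qquad dv_i=\lambda\sum_{j\ne i}F(x_i-x_j)\,dt-\nu v_i\,dt+\sqrt{2\nu}\,dB_i,\qquad \nu=\kappa\lambda^2,
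$$
where the $B_i$ are independent Brownian motions. Let $M$ be the standard Maxwellian and write $dz=M(v)\,dx\,dv$. The grand canonical Gibbs measure
$$
\mu=\frac1{\mathcal Z}\sum_{n\ge0}\frac1{n!}\,e^{-\lambda\sum_{i<j}\Phi(x_i-x_j)}\,dz_0\cdots dz_n
$$
is invariant. With $\varepsilon=\lambda^2$, this is the weak-coupling scaling: about $\varepsilon^{-3}$ particles in a unit box, with interaction range $\varepsilon$ and strength $\sqrt\varepsilon$. In kinetic variables the tagged particle is
$$
Z^\lambda(t)=\big(\lambda^2x_0(t/\lambda^2),\,v_0(t/\lambda^2)\big)\in\mathbb T^3\times\mathbb R^3 .
$$

Define the Landau matrix
$$
A(v)=\int_0^\infty\!\!\iint F(y)\otimes F(y+uw)\,M(v+w)\,dy\,dw\,du
=c_\Phi\int\frac{|w|^2I-w\otimes w}{|w|^3}M(v+w)\,dw .
$$
The second form, with $c_\Phi=\frac1{8\pi}\int_0^\infty r^3\hat\Phi(r)^2dr$, follows by Fourier transform. Set
$$
\mathcal Q=M^{-1}\nabla_v\cdot MA\nabla_v,\qquad \mathcal S=\Delta_v-v\cdot\nabla_v,\qquad \mathcal A_\kappa=v\cdot\nabla_x+\mathcal Q+\kappa\mathcal S .
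$$

**Theorem.** *Fix $T<\infty$ and $\theta\in(0,1)$. Let $\lambda\to0$ with $|\log\lambda|^{-\theta}\le\kappa\le1$ and $\kappa\to\kappa_0$. Let $f_0$ be any probability density on $\mathbb T^3\times\mathbb R^3$, and start the system from $(f_0/M)(Z^\lambda(0))\,\mu$. Then $Z^\lambda$ converges in law in $C([0,T];\mathbb T^3\times\mathbb R^3)$ to the diffusion with generator $\mathcal A_{\kappa_0}$ and initial law $f_0$.*

*In particular, if $\kappa_0=0$, the law of $Z^\lambda(t)$ converges weakly to the solution of the linear Landau equation*
$$
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\big(A(\nabla_vf+vf)\big)=Q_L(f,M).
$$

### Previous results

Deriving Landau dynamics for a dense interacting gas is a classical problem [12]. The best previous results known to me are the following.

* **Weak-coupling scaling.** Bobylev, Pulvirenti and Saffirio [1] proved first-order consistency for the nonlinear equation. Velázquez and Winter [14, 15] treated truncated hierarchies.
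* **Non-interacting backgrounds.** Fixed random media are treated in [7, 8]. Bodineau and Le Bris [2] reach kinetic times without noise for a particle in mean-field interaction with a free gas, in dimension $d\ge4$. They note that no result is known for a genuinely interacting dense gas.
* **Dilute interacting gases.** Catapano [4] and Le Bihan [10] derive linear and linearized Landau equations through the Boltzmann–Grad limit. There $N\varepsilon^2$ diverges very slowly (at most as a power of $\log\log N$ in [10]), whereas here $N\varepsilon^2\sim N^{1/3}$.
* **Interacting mean-field gases.** Duerinckx and Saint-Raymond [6] reach times $N^r$ with $r<1/18$, the kinetic time being $N$. Duerinckx and Le Bihan [5] reach kinetic times for a simplified hierarchy, truncated at order $m_0$, with a velocity diffusion of kinetic strength $\kappa$ on all particles. For $m_0\ge2$ they need $\kappa$ large and $d\ge8$, and for $m_0\ge3$ they need $d\ge28m_0+70$.

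### What is new

To my knowledge, this is the first derivation of a Landau equation at kinetic times from the full dynamics of a dense interacting gas. It holds in dimension three, for arbitrary $T$ and at the level of paths, and the noise may disappear from the limit.

The noise is a regularization in the spirit of Olla, Varadhan and Yau [11]. **I do not prove the case $\nu=0$**, and I do not treat the mean-field scaling.

### Method

The key idea of [1] is to split off a small oscillating part of the distribution and solve for it exactly along the *interacting* flow. This leaves a memory term. We apply that idea to the full density $g$ instead of its marginals. The oscillating part is the change $h=g(\omega+z)-g(\omega)$ caused by inserting one particle.

The source in the equation for $h$ does not depend on the velocity of the inserted particle. Dispersion therefore controls the memory slightly beyond the time $\lambda^{-2/3}$, at which trajectories cease to be straight (Sections 4 and 5). A Nash-type argument then removes all older memory (Section 6). We also use velocity averaging as in [3] and correctors as in [9]. The usefulness of phase mixing and hypoellipticity in this problem is emphasized in [5].

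## 2. Equilibrium estimates

Throughout, $\lambda$ is small and $\Lambda=|\log\lambda|$. Constants in $\lesssim$ do not depend on $\lambda$ or $\kappa$. *Negligible* means $O(\lambda^p)$ for all $p$, and $O(\Lambda^{-\infty})$ means $O(\Lambda^{-p})$ for all $p$. Times are microscopic unless stated otherwise. Fix
$$
u_0=\lambda^{-0.1},\quad \ell=\lambda^{-0.49},\quad \sigma=\lambda^{-2/3},\quad L=\lceil\lambda^{-0.005}\rceil,\quad \tau=L\sigma,\quad \delta=\lambda^{0.38}.
$$

Write $\omega=(z_0;z_1,\dots,z_n)$. The symbols $\mathbb E$, $\mathbb P$ and $\|\cdot\|_p$ refer to $\mu$ or to the stationary process. The generator is $\mathcal L=\mathcal H+\nu\sum_i\mathcal S_{v_i}$, where $\mathcal H$ is the Liouville operator. Its adjoint is $\mathcal L^*=-\mathcal H+\nu\sum_i\mathcal S_{v_i}$. For fixed $\lambda$ and $t$, derivatives of the stochastic flow grow at most exponentially in $n$, and $n$ has all exponential moments. This justifies the differentiations below.

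**Insertion.** Let $\omega+z$ be $\omega$ with an extra particle $z=(x,v)$. Put
$$
U=\sum_{j\ge0}\Phi(x-x_j),\qquad \hat\mu=e^{-\lambda U}dz\,\mu(d\omega),\qquad y=x-x_0,\qquad w=v-v_0,
$$
with $y$ represented in the centred fundamental cube. The definition of $\mu$ gives the Georgii–Nguyen–Zessin identity
$$
\mathbb E\sum_{j\ge1}f(z_j,\omega-z_j)=\int f\,d\hat\mu. \tag{1}
$$

The measure $\hat\mu$ is symmetric in $z_0$ and $z$, and is invariant for the dynamics of $\omega+z$. Denote the generator, semigroup and stationary path measure of that dynamics by $\hat{\mathcal L}$, $\hat P_t$ and $\hat{\mathbb P}$. The last has mass at most $\lambda^{-6}$. By (1), integrating over the inserted path with $\hat{\mathbb E}$ is the same as summing over the paths $j\ge1$ with $\mathbb E$. We write $\langle f,f'\rangle=\int ff'\,d\hat\mu$, and $\|\cdot\|$ for the $L^2(\hat\mu)$ norm.

Iterate (1) and use $U\ge0$. Given $z_0$, or given $(z_0,z)$ under $\hat\mu$, the factorial moment measures of the other particles are then bounded by those of a Poisson process of intensity $dz$. In particular, the number of particles in a given ball of fixed radius has bounded exponential moments.

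**Exceptional events.** Let $n_*$ be the largest number of particles in a ball of radius 2. Take $\zeta\in C_c^\infty$ with $\zeta\ge1_{B(0,3)}$, and set $\Xi=\int\exp(\sum_j\zeta(x-x_j))\,dx$. Then
$$
e^{n_*}\le\Xi,\qquad \mathbb E\,\Xi+\mathbb E|\mathcal L\Xi|\lesssim\lambda^{-6}. \tag{2}
$$
Thus $\{n_*>\Lambda^2\}$ is negligible. Let $\Omega$ be the event that, for all particles and all $0\le t\le t'\le2\tau$,
$$
|v_i(t)|\le\Lambda,\qquad |v_i(t')-v_i(t)|\le\lambda\Lambda^3(1+t'-t).
$$
Its complement is negligible under $\mathbb P$ and $\hat{\mathbb P}$. This follows from stationarity, (2), Gaussian tails, and a union bound over particles and unit time intervals.

All path variables below have moments bounded by powers of $\lambda^{-1}$, so negligible events contribute negligibly to them. On $\Omega$, a pair that interacts before time $2\tau$ stays within distance $\lambda^{-1}$ throughout $[0,2\tau]$. It therefore does not wind around the torus.

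**Lemma 1.** *Let $R_i=\sup_{t\le2\tau}|v_i(t)-v_i(0)|$ and*
$$
W=\sum_{j\ge1}\frac{1_{\{|x_j-x_0|\le1\}}}{|v_j-v_0|+\delta}.
$$
*Then $\|R_0\|_6\lesssim\lambda^{0.57}$. Moreover, for every random variable $X\ge0$ and interval $I$ with $|I|\ge\ell$,*
$$
\mathbb E\Big[X\int_IW_t\,dt\Big]\lesssim|I|\big(\mathbb EX+\lambda^{0.24}\|X\|_2\big). \tag{3}
$$

*Proof.* Condition on $z_0$ with $|v_0|\le\Lambda$. For $t\le\ell$, let $f(z)$ be a component of $1_{\{|v|\le\Lambda\}}\int_0^tF(y+uw)\,du$, and let $S=\sum_{j\ge1}f(z_j)$. We have
$$
\int f\,dx=0,\qquad \int|f|\,dx\lesssim t,\qquad |f|\lesssim\min(t,|w|^{-1}).
$$
Hence $\int|f|^kdz\lesssim t^{k/2}$ for $k=2$ and $k=6$, and by interpolation for the values between. By (1),
$$
\mathbb ES^6=\int f\,\mathbb E[e^{-\lambda U}(S+f)^5]\,dz\lesssim\lambda t\|S\|_6^5+\sum_{k=2}^6t^{k/2}\|S\|_6^{6-k}.
$$
In the term containing $S^5$ we used $\int f\,dz=0$ to replace $e^{-\lambda U}$ by $e^{-\lambda U}-1$. It follows that $\|S\|_6\lesssim\sqrt t$.

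Let $\xi_j(u)=x_j(u)-x_j(0)-uv_j(0)$. On $\Omega$ we have $|\xi_j(u)|\le1/2$ for $u\le\ell$. So the true force on particle 0 differs from the force along free trajectories by at most
$$
C\lambda\sum_{j:\,|x_j(u)-x_0(u)|\le2}\big(|\xi_0(u)|+|\xi_j(u)|\big).
$$
By Hölder's inequality and exchangeability, the $L^6$ norm of this is $\lesssim\lambda\Lambda^2\|\xi_0(u)\|_6$, up to a negligible term. Thus $\gamma(t)=\sup_{u\le t}\|v_0(u)-v_0(0)\|_6$ satisfies
$$
\gamma(t)\lesssim\lambda\sqrt t+\lambda\Lambda^2t^2\gamma(t).
$$
Since $\lambda\Lambda^2\ell^2\to0$, we get $\gamma(t)\lesssim\lambda\sqrt t$ for $t\le\ell$. Stationarity and dyadic chaining bound the $L^6$ norm of the oscillation of $v_0$ on $[0,\ell]$ by $\sum_k2^{k/6}\gamma(2^{-k}\ell)\lesssim\lambda\sqrt\ell$. Summing over blocks gives $\|R_0\|_6\lesssim\lambda\tau\ell^{-1/2}\lesssim\lambda^{0.57}$.

For (3), now take
$$
f(z)=\frac{2\cdot1_{\{|w|\le2\Lambda\}}}{|w|+\delta}\int_0^\ell1_{\{|y+uw|\le2\}}\,du,\qquad S=\sum_{j\ge1}f(z_j).
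$$
On $\Omega$ we have $\int_0^\ell W_t\,dt\le S$. Also $\bar S:=\int f\,dz\lesssim\ell$ and $\int f^2dz\lesssim\ell\Lambda$. Given $z_0$, (1) yields
$$
\mathbb E(S-\bar S)_+^2\le\int f\,\mathbb E\big[(S+f-\bar S)_+-(S-\bar S)_+\big]dz\le\int f^2dz .
$$
So $\ell^{-1}\int_0^\ell W_t\,dt$ is at most a constant plus a variable of $L^2$ norm $\lesssim\sqrt{\Lambda/\ell}\lesssim\lambda^{0.24}$. Cover $I$ by blocks of length $\ell$ and apply Cauchy–Schwarz. ∎

## 3. The insertion defect

Call $(g_t)_{0\le t\le T\lambda^{-2}}$ *admissible* if:

* $g_0$ is a function of $z_0$;
* $\partial_tg=\mathcal L^*g$, except at no more than $\lambda^{-3}$ times $t_i$, at which $g$ is multiplied by a function $G_i(z_0)$;
* $g_0$ and the $G_i$ are complex $C_b^\infty$ functions of modulus at most 1.

Then $|g_t|\le1$, and
$$
\mathbb E[g_t\psi]=\mathbb E\Big[g_0(z_0(0))\prod_{t_i\le t}G_i(z_0(t_i))\,\psi(\omega_t)\Big].
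$$
All estimates below are uniform over admissible families. Put $|\nabla g|^2=\sum_{j\ge0}|\nabla_{v_j}g|^2$ and
$$
D_t^2=\mathbb E\big[n_*^2e^{\lambda\|\Phi\|_\infty n_*}|\nabla g_t|^2\big],\qquad \mathcal D_t^2=\int_0^tD_s^2\,ds .
$$

We have $(\partial_t-\mathcal L^*)|g|^2=-2\nu|\nabla g|^2$, and multiplications decrease $|g|$. Testing against 1 and against $\Xi$ gives
$$
2\nu\int_0^t\mathbb E|\nabla g|^2\le1-\|g_t\|_2^2,\qquad \nu\int_0^t\mathbb E[\Xi|\nabla g|^2]\lesssim\lambda^{-8}.
$$
On $\{n_*>\Lambda^2\}$ the weight in $D_t^2$ is at most $e^{-\Lambda^2/2}\Xi$. Therefore
$$
\mathcal D_t\lesssim\Lambda^3\lambda^{-1}(1-\|g_t\|_2^2)^{1/2}+1. \tag{4}
$$

Define $h_t(z,\omega)=g_t(\omega+z)-g_t(\omega)$. Then $h_0=0$ and $|h|\le2$, and $h$ is multiplied by $G_i$ at time $t_i$. Since
$$
\hat{\mathcal H}=\mathcal H+v\cdot\nabla_x+\lambda\sum_{j\ge0}F(x-x_j)\cdot(\nabla_v-\nabla_{v_j}),
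$$
the equation for $h$ between these times can be written in two ways:
$$
\partial_th=\hat{\mathcal L}^*h+\lambda J,\qquad J=\sum_{j\ge0}F(x-x_j)\cdot\nabla_{v_j}g(\omega), \tag{5}
$$
$$
\partial_th=(\mathcal L^*-v\cdot\nabla_x+\nu\mathcal S_v)h+\lambda\Sigma,\qquad \Sigma=\sum_{j\ge0}F(x-x_j)\cdot(\nabla_{v_j}-\nabla_v)g(\omega+z). \tag{6}
$$
Note that $J$ does not depend on $v$. By Cauchy–Schwarz and (1),
$$
J_t,\ \Sigma_t\text{ and }\nabla_vh_t\text{ have norm }\lesssim D_t\text{ in }L^2(dz\otimes\mu),\text{ hence also in }L^2(\hat\mu). \tag{7}
$$

**Lemma 2.** *Let $m_t(x,\omega)=\int h_t\,(1,v)\,M\,dv$ and $\mathfrak m_t(\rho)^2=\mathbb E\sup_c\int_{|x-c|\le\rho}|m_t|^2dx$. For $1\le\rho\le\lambda^{-1}$,*
$$
\int_0^t\mathfrak m_s(\rho)^2ds\lesssim\lambda\rho\,\mathcal D_t^2 .
$$

*Proof.* Expand in orthonormal Fourier modes in $x$. In this proof, norms are $L^2$ norms in $s\in[0,t]$, $\omega$ and, where present, $v$. Put $d_k^2=\|\Sigma_k\|^2+\|\nabla_vh_k\|^2$, so that $\sum_kd_k^2\lesssim\mathcal D_t^2$.

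Let $m_k(s,u)=\int h_k(s)e^{-iuk\cdot v}(1,v)M\,dv$, extended by zero to $s<0$. By (6),
$$
(\partial_s-\partial_u-\mathcal L^*)m_k=\int(\lambda\Sigma_k+\nu\mathcal S_vh_k)\,e^{-iuk\cdot v}(1,v)M\,dv .
$$
Both $e^{s\mathcal L^*}$ and the multipliers are contractions of $L^2(\mu)$. Duhamel's formula, with one integration by parts in the $\mathcal S_v$ term, gives
$$
\|m_k(\cdot,0)\|\le\|m_k(\cdot-u,u)\|+C(\lambda u+\lambda^2|k|u^2)\,d_k .
$$
For $k=0$, take $u=t$ to get $\|m_0(\cdot,0)\|\lesssim\lambda^{-1}d_0$. For $k\ne0$, integration by parts and the Gaussian Poincaré inequality give
$$
\|m_k(\cdot,u)\|\le\frac{C}{|k|u}\big(d_k+\|m_k(\cdot,0)\|\big).
$$
Choosing $u=2C\max(|k|^{-1},(\lambda|k|)^{-1/2})$, we find
$$
\|m_k(\cdot,0)\|\lesssim\big(\lambda+\sqrt{\lambda/|k|}+\lambda/|k|\big)d_k .
$$

The modes $|k|>1/\rho$ therefore have total norm $\lesssim\sqrt{\lambda\rho}\,\mathcal D_t$. The sum $m'$ of the remaining modes satisfies $\|\nabla_xm'\|+\lambda^2\|m'\|\lesssim\sqrt{\lambda/\rho}\,\mathcal D_t$. Sobolev's inequality on the torus of side $\lambda^{-2}$ gives the same bound in $L^2_{s,\omega}L^6_x$. Passing from $L^6_x$ to $L^2_x$ on any ball of radius $\rho$ costs a factor $C\rho$. ∎

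## 4. The memory term

Let $1\le H\lesssim\sigma$. Let $\psi(z_0)$ satisfy $|\nabla_v^j\psi|\lesssim H^j$ for $0\le j\le3$ and $|\nabla_x\nabla_v\psi|\lesssim\lambda^2H$. Set
$$
a=-F(y)\cdot\nabla_v\psi(z_0),\qquad a_u=\hat P_ua .
$$
By (1), between multiplication times,
$$
\frac d{dt}\mathbb E[g_t\psi]=\mathbb E[g_t(v\cdot\nabla_x+\nu\mathcal S)\psi]+\lambda\langle g_t,a\rangle+\lambda\langle h_t,a\rangle, \tag{8}
$$
where $g_t$ in the bracket means $g_t(\omega)$. Put $\mathcal R_t=\lambda^{0.05}D_t+u_0\mathfrak m_t(2)+\lambda^{1/2}$. By Lemma 2,
$$
\int_0^t\mathcal R_s\,ds\lesssim\lambda^{0.05}\sqrt t\,\mathcal D_t+\lambda^{1/2}t. \tag{9}
$$

**Lemma 3.** *We have $|\langle g_t,a\rangle|\lesssim\lambda H\mathcal R_t$. For $u_0\le s\le2\tau$,*
$$
\Big|\Big\langle J_t,\int_0^sa_u\,du\Big\rangle-\mathbb E[g_t\mathcal Q\psi]\Big|\lesssim H\mathcal R_t .
$$
*For $s\le u_0$ the left side is $\lesssim Hu_0D_t$.*

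*Proof.* The last assertion follows from (7), the bound $\|a_u\|\lesssim H$, and the identity $\mathbb E[g\mathcal Q\psi]=-\mathbb E[\nabla_{v_0}g\cdot A\nabla_v\psi]$.

*Long memory.* Let $q_u(z,\omega)$ be the probability of $\Omega\cap\{|y_u|\le1\}$ given the initial state. Then $|a_u|\lesssim Hq_u$, up to an error negligible in $L^2(\hat\mu)$. Put $\bar q_u=\int q_uM\,dv$.

Every function $0\le f\le1$ on $\mathbb R^3$ satisfies $(\int f)^2\lesssim\int f(v)|v-c|^3dv$ for each $c$, because a ball minimizes the right side at given mass. Apply this with $f=q_uM$ and $c=v_0-y/u$. On $\Omega\cap\{|y_u|\le1\}$ we have $|w+y/u|\le u^{-1}+R_0+R_z$. Hence
$$
\|\bar q_u\|^2\lesssim\hat{\mathbb E}\big[1_{\{|y_u|\le1\}}(u^{-1}+R_0+R_z)^3\big]\lesssim u^{-3}+\|R_0\|_6^3 .
$$
The last step uses the symmetry of the two labelled particles, (1) and Cauchy–Schwarz. Since $J_t$ and $U$ do not depend on $v$,
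$$
\int_{u_0}^{2\tau}|\langle J_t,a_u\rangle|\,du\lesssim HD_t\big(u_0^{-1/2}+\tau\lambda^{0.855}\big)\lesssim\lambda^{0.05}HD_t .
$$

*Short memory.* For $u\le u_0$, let $a_u^0=-F(y+uw)\cdot\nabla_v\psi(z_0)$. Direct differentiation and the local moment bounds give
$$
\|(\hat{\mathcal L}-\partial_u)a_u^0\|\lesssim H\big(\lambda(u+H)+\lambda^2(u+H)^2\big)\lesssim H\lambda^{1/3}.
$$
Thus $\|a_u-a_u^0\|\lesssim H\lambda^{1/3}u$. In $\int_0^{u_0}\langle J_t,a_u\rangle du$, replace $a_u$ by $a_u^0$ and then $e^{-\lambda U}$ by 1. The total cost is $\lesssim HD_t(\lambda^{1/3}u_0^2+\lambda u_0)\lesssim H\mathcal R_t$. What remains is
$$
\mathbb E\sum_{j\ge0}\nabla_{v_j}g_t\cdot\vartheta(x_j,z_0),\qquad \vartheta(x',z_0)=\int_0^{u_0}\!\!\int F(x-x')\,a_u^0\,dz\,du .
$$

The $u$-integrand defining $A$ is $O(u^{-3})$, and periodic images contribute negligibly. So the term $j=0$ equals
$$
-\mathbb E[\nabla_{v_0}g_t\cdot A\nabla_v\psi]+O(HD_tu_0^{-2})=\mathbb E[g_t\mathcal Q\psi]+O(H\mathcal R_t).
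$$

By (1) and Gaussian integration by parts, the terms $j\ge1$ sum to $\int h_t\,v\cdot\vartheta(x,z_0)\,d\hat\mu$. The function $\vartheta(\cdot,z_0)$ is a superposition, of total mass $u_0$, of functions bounded by $CH$ and supported in balls of radius 2. Replace $e^{-\lambda U}$ by 1, using $|h|\le2$. The sum is then seen to be $\lesssim Hu_0(\mathfrak m_t(2)+\lambda)\lesssim H\mathcal R_t$.

*Static term.* Expand $e^{-\lambda U}$, and use $\int F=0$ and $(F*\Phi)(0)=0$:
$$
\langle g_t,a\rangle=-\lambda\,\mathbb E\Big[g_t\nabla_v\psi\cdot\sum_{j\ge1}(F*\Phi)(x_0-x_j)\Big]+O(\lambda^2H).
$$
Apply (1), write $g_t(\omega+z)=g_t(\omega)+h_t$, and replace $e^{-\lambda U}$ by 1 at a further cost $O(\lambda^2H)$. The part containing $g_t(\omega)$ vanishes because $\int F*\Phi=0$. The part containing $h_t$ is $O(\lambda H\mathfrak m_t(2))$. ∎

## 5. Velocity increments beyond the time $\sigma$

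For $\sigma\le s\le\tau$, define
$$
Y_i=\lambda^{-1}s^{-3/2}\int_0^{2s}|v_i(t)-v_i(0)|\,dt .
$$

**Lemma 4.** *For every $p\ge1$ and $K\ge1$, uniformly in $s\in[\sigma,\tau]$,*
$$
\mathbb E[Y_0^21_{\{Y_0>K\}}]\le C_p(K^{-p}+\lambda^{0.03}).
$$

*Proof.* We may take $p$ to be an integer, and constants may depend on it. Let $t\le2s$ and $\Delta_t=v_0(t)-v_0(0)$. Take $\eta\in\mathbb R^3$ such that $\beta=\lambda\sqrt s\,|\eta|$ satisfies $\lambda^{1/5}\le\beta\lesssim1$. Then $H=|\eta|$ satisfies $\lambda^{-0.4}\le H\lesssim\sigma$. Put
$$
\alpha(v)=\lambda^2\eta\cdot(A(v)+\kappa I)\eta,\qquad \chi_k(t)=\mathbb E\big[\alpha(v_0(0))^ke^{i\eta\cdot\Delta_t}\big].
$$
The matrix $A$ and its derivatives are bounded, so $|\alpha|+|\nabla\alpha|\lesssim\beta^2/s$.

Use (8) with $\psi=e^{i\eta\cdot v}$, with $g_0=(s\alpha/C\beta^2)^ke^{-i\eta\cdot v}$, and with no multipliers. Since $h_0=0$, (5) gives
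$$
\int_0^t\langle h_{t'},a\rangle\,dt'=\lambda\int_0^t\Big\langle J_{t'},\int_0^{t-t'}a_u\,du\Big\rangle dt' .
$$
Also
$$
\lambda^2(\mathcal Q+\kappa\mathcal S)\psi=-\alpha\psi+O\big(\lambda^2H(1+|v|)\big),\qquad |\alpha(v_0(t))-\alpha(v_0(0))|\lesssim R_0\beta^2/s .
$$
Lemma 3 applies; its last assertion covers the times $t-t'\le u_0$, since $u_0^{3/2}\le\lambda^{0.05}\sqrt s$. Together with (4), (9) and Lemma 1, it gives
$$
\Big|\chi_k(t)-\chi_k(0)+\int_0^t\chi_{k+1}\Big|\lesssim(\beta^2/s)^k\lambda^{0.04}(\beta^2+\beta\epsilon_k), \tag{10}
$$
where $\epsilon_k=(1-\|g_t\|_2^2)^{1/2}\le1$.

For $k=0$ we have $|\chi_0(t)|\le\|g_t\|_2$. So (10) gives $\epsilon_0^2\le2|1-\chi_0(t)|\lesssim\beta^2+\beta\epsilon_0$, and hence $\epsilon_0\lesssim\beta$. Iterating (10),
$$
\mathbb Ee^{i\eta\cdot\Delta_t}=\sum_{k<p}\frac{(-t)^k}{k!}\mathbb E\alpha^k+O(\beta^{2p}+\lambda^{0.04}\beta^2).
$$
The sum is a polynomial in $\eta$ of degree less than $2p$. The central difference of order $2p$ over the points $j\eta$, $|j|\le p$, annihilates it. Therefore
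$$
\mathbb E\big(2-2\cos(\eta\cdot\Delta_t)\big)^p\lesssim\beta^{2p}+\lambda^{0.04}\beta^2 .
$$

Take $\eta$ along a coordinate axis and average over $\beta\in[8/K,16/K]$. If $|\Delta_t|>K\lambda\sqrt s$, the average of the cosine is at most $1/2$ for at least one axis. By Jensen's inequality,
$$
\mathbb P(|\Delta_t|>K\lambda\sqrt s)\lesssim K^{-2p}+\lambda^{0.04}K^{-2}\qquad(1\le K\le\lambda^{-1/5}).
$$
For larger $K$, Lemma 1 gives the bound $C\lambda^{-0.6}K^{-6}$. Integrating these tails, for $p\ge2$,
$$
\mathbb E\big(|\Delta_t|/(\lambda\sqrt s)-K\big)_+^2\lesssim K^{2-2p}+\lambda^{0.03}.
$$
Finally, $Y_0/2$ is the time average of $|\Delta_t|/(\lambda\sqrt s)$, so Jensen's inequality concludes the proof. ∎

## 6. Loss of old memory

From now on $H=1$. Let $w_\perp$ be the component of $w$ orthogonal to $y$. For fixed $(x,\omega)$, any function $f(v)$ and all small $r$,
$$
\int|f|^2M\lesssim\int_{|w_\perp|>r}|f|^2M+r^2\int|\nabla f|^2M, \tag{11}
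$$
$$
\int\frac{|f|^2M}{(|w_\perp|+\lambda)^2}\lesssim\Lambda^2\int(|f|^2+|\nabla f|^2)M. \tag{12}
$$

To prove these, put $\tilde f=f\sqrt M$, so that $\|\tilde f\|_{H^1}^2\lesssim\int(|f|^2+|\nabla f|^2)M$. For (11), compare $\tilde f$ with its translate by a vector of length $3r$ orthogonal to $y$, and absorb the term $Cr^2\int|f|^2M$. For (12), apply Hölder's inequality in each plane orthogonal to $y$, together with
$$
\|\tilde f\|_{L^{2\Lambda}(\mathbb R^2)}^2\lesssim\Lambda\|\tilde f\|_{H^1(\mathbb R^2)}^2,\qquad \|(|\cdot|+\lambda)^{-2}\|_{L^{\Lambda/(\Lambda-1)}(\mathbb R^2)}\lesssim\Lambda .
$$

**Lemma 5.** *The function $\phi=\tau^{-1}\int_\tau^{2\tau}a_u\,du$ splits as $\phi'+\phi''$, where $\phi'$ is supported in $\{|y|\le\lambda^{-1}\}$ and*
$$
\|(|w_\perp|+\lambda)\phi'\|=\lambda\,O(\Lambda^{-\infty}),\qquad \|\phi''\|_{L^1(\hat\mu)}\lesssim\lambda^{1.1}.
$$

*Proof.* **Step 1: slow and strongly deflected pairs.** Let
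$$
\mathcal G=\Omega\cap\{|w|\ge\delta,\ R_0+R_z\le\delta/(10L)\},
$$
where $w$ is the initial relative velocity. On $\Omega\setminus\mathcal G$, either $|w_u|\le2\delta$ for all $u\le2\tau$, or one of $R_0,R_z$ exceeds $\delta/(20L)$. By stationarity, (1) and Lemma 1,
$$
\hat{\mathbb P}(\{|y_u|\le1\}\setminus\mathcal G)\lesssim\delta^3+\Lambda^2(L\lambda^{0.57}/\delta)^6\lesssim\lambda^{1.1}.
$$

Let $s\in[\sigma,\tau]$, and let $I\subset[s,2s]$ be an interval with $|I|\ge\sigma$. The function $B_I=\int_Ia_u\,du$ is a conditional expectation given the initial state. Split it as $B_I'+B_I''$ by inserting $1_{\mathcal G}$ and $1_{\mathcal G^c}$. Since $|B_I''|\lesssim|I|$,
$$
\|B_I''\|_{L^1(\hat\mu)}\lesssim|I|\lambda^{1.1},\qquad \|B_I''\|^2\lesssim|I|^2\lambda^{1.1}\lesssim|I|\lambda^{0.4}. \tag{13}
$$
Set $\phi'=\tau^{-1}B'_{[\tau,2\tau]}$ and $\phi''=\tau^{-1}B''_{[\tau,2\tau]}$. The support property and the $L^1$ bound follow.

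**Step 2: localization in a velocity tube.** Let $\Theta=\int_I1_{\{|y_u|\le1\}}du$. On $\mathcal G$, the component of $y_u$ along $w$ increases at speed at least $|w|/2$. So $\Theta\le4/|w|$, and
$$
1_{\mathcal G}\Theta^2\lesssim\int_I\frac{1_{\{|y_u|\le1\}}}{|w_u|+\delta}\,du .
$$
By (1) and (3), every functional $X\ge0$ of the path of particle 0 satisfies
$$
\hat{\mathbb E}[1_{\mathcal G}\Theta^2X]\lesssim|I|\big(\mathbb EX+\lambda^{0.24}\|X\|_2\big). \tag{14}
$$
By symmetry, the same bound holds when $X$ on the left is evaluated on the inserted path.

Suppose $\mathcal G$ holds and $|y_u|\le1$ for some $u\in I$. Since $s^{-1}\le\lambda\sqrt s$,
$$
|w_\perp|\le|w+y/u|\le\lambda\sqrt s\,(1+Y_0+Y_z).
$$
Fix $K=\Lambda^{(1-\theta)/4}$ and $r_s=3K\lambda\sqrt s$. Apply (14) with $X=1$ and with $X=Y_i^21_{\{Y_i>K\}}$. Lemma 1 gives $\|Y_0^2\|_2\lesssim\lambda^{-0.2}$. So Lemma 4 and the conditional Jensen inequality yield, uniformly in $s$ and $I$,
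$$
\|B_I'\|^2\lesssim|I|,\qquad \big\||w_\perp|1_{\{|w_\perp|>r_s\}}B_I'\big\|^2=\lambda^2s|I|\,O(\Lambda^{-\infty}). \tag{15}
$$

**Step 3: decay.** Put $b_s=B_{[s,s+\sigma]}$ and $e(s)=\sigma^{-1}\|b_s\|^2$. Since $\partial_sb_s=\hat{\mathcal L}b_s$, the function $e$ is nonincreasing for all $s\ge0$, and
$$
-e'(s)\ge2\kappa\lambda^2\sigma^{-1}\|\nabla_vb_s\|^2 .
$$
By (13) and (15), $e(\sigma)\lesssim1$. Apply (11) with $r=r_s$, and bound the mass outside the tube by (13) and (15). This gives
$$
e(s)\le\epsilon-CK^2\kappa^{-1}s\,e'(s)\qquad(\sigma\le s\le\tau),
$$
with $\epsilon=O(\Lambda^{-\infty})$ independent of $s$. Integrating,
$$
e(\tau)\le\epsilon+CL^{-\kappa/(CK^2)}\le\epsilon+C\exp\big(-c\Lambda^{(1-\theta)/2}\big)=O(\Lambda^{-\infty}).
$$

**Step 4: almost orthogonality.** On $\mathcal G$, the condition $|y_u|\le1$ implies $|y+uw|\le1+\sigma\delta/5$. Hence $\big||y|/|w|-u\big|\le\sigma$. Divide $[\tau,2\tau]$ into $L$ intervals $I_k$ of length $\sigma$. At most four of the functions $B'_{I_k}$ are nonzero at any point. Therefore
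$$
\|\phi'\|^2\le4\tau^{-2}\sum_k\|B'_{I_k}\|^2\lesssim\tau^{-1}\big(e(\tau)+\lambda^{0.4}\big)=\tau^{-1}O(\Lambda^{-\infty}).
$$
Use this bound on $\{|w_\perp|\le r_\tau\}$, where $(|w_\perp|+\lambda)^2\lesssim K^2\lambda^2\tau$. Use (15) on the complement. ∎

## 7. Proof of the theorem

**Proposition 6.** *Let $\Psi\in C_c^\infty(\mathbb T^3\times\mathbb R^3)$ and $\psi(x,v)=\Psi(\lambda^2x,v)$. Let $g$ be admissible, and let $0\le t'\le t''\le T\lambda^{-2}$. Suppose each multiplier used in $(t',t'']$ equals 1 whenever $v$ lies in a fixed neighbourhood of the velocity support of $\Psi$. Then, uniformly in $g$, $t'$ and $t''$,*
$$
\mathbb E[g_{t''}\psi]-\mathbb E[g_{t'}\psi]-\lambda^2\int_{t'}^{t''}\mathbb E\big[g_t\,(\mathcal A_\kappa\Psi)(\lambda^2x_0,v_0)\big]dt=O(\Lambda^{-\infty}).
$$

*Proof.* Define the corrector $\Gamma=\tau^{-1}\int_\tau^{2\tau}\int_0^sa_u\,du\,ds$. It satisfies $\hat{\mathcal L}\Gamma=\phi-a$ and $\|\Gamma\|_{L^1(\hat\mu)}\lesssim\tau$. By (5), between multiplication times,
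$$
\langle h_t,a\rangle=\lambda\langle J_t,\Gamma\rangle+\langle h_t,\phi\rangle-\frac d{dt}\langle h_t,\Gamma\rangle .
$$
Insert this in (8) and integrate. The multipliers do not change $\mathbb E[g_t\psi]$. They change $\langle h_t,\Gamma\rangle$ negligibly, because on $\Omega$ the velocity moves by $o(1)$ in time $2\tau$. The total derivative therefore contributes $O(\lambda\tau)$.

By Lemma 3, (4) and (9), replacing $\lambda^2\langle J_t,\Gamma\rangle+\lambda\langle g_t,a\rangle$ by $\lambda^2\mathbb E[g_t\mathcal Q\psi]$ costs
$$
C\lambda^2\int\mathcal R_t\,dt\lesssim\lambda^{0.05}\Lambda^3 .
$$
The term containing $\phi''$ contributes $O(\lambda\cdot\lambda^{-2}\cdot\lambda^{1.1})=O(\lambda^{0.1})$.

Finally, Lemma 5, (12), (7) and the Gaussian Poincaré inequality give
$$
|\langle h_t,\phi'\rangle|\le\lambda\,O(\Lambda^{-\infty})\big(D_t+\mathfrak m_t(\lambda^{-1})\big).
$$
By Lemma 2 and (4), the time integral of the last bracket is $O(\Lambda^3\lambda^{-2})$. Hence $\lambda\int|\langle h_t,\phi'\rangle|\,dt=O(\Lambda^{-\infty})$. ∎

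We now use kinetic time. We first treat the stationary process, whose velocity we denote by $V$.

**Tightness.** Fix $r\in(0,1)$ and $c\in\mathbb R^3$. For $k=1,\dots,4$, choose velocity cutoffs $0\le\Psi_k\le1$ that equal 1 on $B(c,(2k-1)r)$ and are supported in $B(c,2kr)$. We may arrange that $|\mathcal A_\kappa\Psi_k|\le b:=C_r(1+|c|)$.

Take $g_0=\Psi_1$, and multiply by $\Psi_4$ at every integer microscopic time. For $k=2,3$, set
$$
\mathcal E_k(t)=\mathbb Eg_0-\mathbb E[g_{t/\lambda^2}\Psi_k],\qquad\text{so that }\mathcal E_k(0)=0 .
$$
Proposition 6 gives $\mathcal E_2(t)\le bt+o(1)$. Since $|\mathcal A_\kappa\Psi_3|\le b(1-\Psi_2)$ and the mass of $g\ge0$ is nonincreasing, it also gives
$$
\mathcal E_3(t)\le b\int_0^t\mathcal E_2+o(1)\le b^2t^2+o(1).
$$

Consider a path that starts in $B(c,r)$ and leaves $B(c,9r)$ before time $t$. Outside a negligible event, it meets a zero of $\Psi_4$ at a multiplication time before $t$. Such paths therefore have probability at most $\mathcal E_3(t)+o(1)$. Cover $\{|v|\le\log(1/t)\}$ by balls of radius $r$, and use the Gaussian tail of $V(0)$. For small $t$ this gives
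$$
\limsup_{\lambda\to0}\mathbb P\Big(\sup_{u\le t}|V(u)-V(0)|>10r\Big)\le C_rt^2\log^5(1/t)=o(t).
$$
With stationarity, this is the standard tightness criterion in $C([0,T])$. The position is the integral of $V$, so $Z^\lambda$ is tight.

**Identification of the limit.** Apply Proposition 6 with multipliers that are fixed smooth functions of $Z^\lambda$ at finitely many times no later than the start of the test interval. It shows that every limit point solves the martingale problem for $\mathcal A_{\kappa_0}$ with initial law $M\,dx\,dv$.

The matrix $A+\kappa_0I$ is nonnegative and has bounded second derivatives, so its square root is Lipschitz. The drift is locally Lipschitz with linear growth. The martingale problem is therefore well posed [13], and the stationary process converges.

**General initial data.** Under $\mu$, the law of $Z^\lambda(0)$ is $M\,dx\,dv$ for every $\lambda$. Weighting by a bounded continuous function of $Z^\lambda(0)$ preserves the convergence. Approximating $f_0/M$ by such functions in $L^1(M\,dx\,dv)$ approximates the path laws in total variation, uniformly in $\lambda$. This proves the theorem. ∎
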